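\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\rem}{\medskip\noindent\underline{\it Remark:} }
\newcommand{\step}[1]{\medskip\noindent\underline{\it Step #1:} }
\newcommand{\BL}{\mathbb L}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\I}{{\rm i}}
\newcommand{\pl}{\partial}
\newcommand{\iy}{\infty}
\newcommand{\lb}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\MR}{\mathcal M}

\title{Which Statistics Can Occur at a Split Cusp?\\ A Classification of Doubly Interlacing Gibbs Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
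\begin{document}
\maketitle

\begin{abstract}
Near a split cusp of the arctic curve, the lozenges of one type form an infinite doubly interlacing array, and its scaling limits are Gibbs measures for uniform resampling. We show that this property forces the form of the limit. The only assumption is that the array is dense: it eventually fills in below any fixed level, at an arbitrary rate. Then every extremal Gibbs measure is determinantal and is determined by a single meromorphic function. This function is the exponential of a cubic times a ratio of canonical products, whose zeros and poles record the paths that escape linearly (the wanderers). Without wanderers one obtains the cusp-Airy process, up to an affine map and one tilting parameter. No explicit kernel, growth exponent or stationarity is assumed.
\end{abstract}

\tableofcontents

\section{General introduction}

The singular points of arctic curves of polygons were listed by Astala, Duse, Prause and Zhong \cite{ADPZ}, and each type is expected to carry a universal point process. This has been established at turning points by Aggarwal and Gorin \cite{AG} and, under genericity assumptions, at smooth points by Aggarwal and Huang \cite{AH1} and at ordinary cusps by Huang, Yang and Zhang \cite{HYZ}.

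Nonconvex polygons also produce {\em split cusps}, where two different solid phases enter the cusp along a lattice line. Duse, Johansson and Metcalfe \cite{DJM} found the cusp-Airy process there, by analysing an explicit kernel. For hexagons with two opposite cuts, Adler, Johansson and van Moerbeke \cite{AJvM1,AJvM2} found the discrete tacnode process, with $r$ dots on each line of a strip. Adler and van Moerbeke \cite{AvM} then let $r\to\iy$ near a cut and proposed a further statistic, the transversal cusp-Airy process. The literature on split cusps rests on such integrable examples; see the discussions in \cite{HYZ,Hu}.

\medskip
{\bf Motivation and open questions:} The question behind \cite{AvM} is how many statistics can live at a split cusp. It can be posed without choosing a model, since all limits inherit the same resampling property from the uniform measure on tilings.

At a turning point the corresponding question has a classical answer. Olshanski and Vershik \cite{OV} classified the Gibbs measures on triangular interlacing arrays, and Okounkov and Reshetikhin \cite{OR} used this to explain the appearance of the GUE-minor process. At a smooth point, Aggarwal and Huang \cite{AH2} proved that the Brownian Gibbs property and a parabolic top curve characterize the Airy line ensemble. At a split cusp, each line carries infinitely many dots and the array grows in two directions. Conditioning on a distant boundary then leaves a two-sided problem with no explicit solution.

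This paper treats that case. The kernels which arise are multi-line versions of the Airy kernels with wanderers of Borodin and P\'ech\'e \cite{BP}, Adler, Ferrari and van Moerbeke \cite{AFvM} and Dimitrov \cite{Di}. Those works construct examples; here the kernel is deduced from the Gibbs property.

The proof studies how the kernel of a large finite piece of the array responds to its boundary. Each boundary point contributes a term of rank one. A position identity and density show that all these terms are resolvents of a single pair of functions. Dilation invariance and total positivity then give a linear equation for this pair, which is solved by a Phragm\'en--Lindel\"of argument. The device of removing poles one at a time, to see that their multiplicities are integers, goes back to the theory of totally positive sequences \cite{AESW}.

\section{Doubly interlacing arrays and the cusp-Airy kernel with wanderers}

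{\em The model and main results.} An {\em array} consists of dots $x^\tau_1>x^\tau_2>\dots$ on each line $\tau\in\mathbb Z$, such that
\begin{equation}\label{interlace}
x^{\tau'}_{i+1}<x^\tau_i<x^{\tau'}_i\qquad\mbox{whenever }|\tau'-\tau|=1,\ |\tau'|=|\tau|+1 .
\end{equation}
This is the pattern of lozenges at a split cusp. It is also the upper end of the doubly interlacing sets of \cite{AvM} when $r\to\iy$.

A law $\BP$ on arrays is a {\em Gibbs measure} if any finite set of dots, given all the others, is uniformly distributed subject to (\ref{interlace}). A strictly interlacing limit of uniform tilings has this property, since uniform measures on the lattice points of a polytope tend to Lebesgue measure. Every Gibbs measure is a mixture of {\em extremal} ones, which are those with trivial tail \cite[Ch.~7]{Ge}.

An array is {\em dense} if $x_1^\tau\to+\iy$ as $|\tau|\to\iy$ and, for every $K$,
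\begin{equation}\label{dense}
x^\tau_i-x^\tau_{i+1}\to0\qquad\mbox{as }|\tau|+i\to\iy\mbox{ with }x^\tau_{i+1}\le K .
\end{equation}
We call $\BP$ dense if almost every array is. This passes to the extremal components. The cusp-Airy process is dense; see Proposition \ref{example}.

Let $E(u)=(1-u)e^{u+u^2/2}$. Given $x_0,t_0\in\mathbb R$, $c\ge0$ and nonincreasing sequences $\alpha_j,\beta_j\ge0$ with $\sum(\alpha_j^3+\beta_j^3)<\iy$, set
\begin{equation}\label{Psi}
\Psi(z)=e^{-x_0z-t_0z^2/2-cz^3/3}\prod_{j\ge1}\frac{E(\beta_jz)}{E(-\alpha_jz)},\qquad \Psi^*(z)=\frac1{\Psi(-z)} .
\end{equation}
Let $\mathcal C$ run upwards along the two rays $\arg z=\pm3\pi/4$, with a small detour to the right of $0$, and define
\begin{equation}\label{A}
A^\Psi_\tau(\xi)=\int_{\mathcal C}\Psi(z)e^{z\xi}\frac{dz}{2\pi\I\,z^\tau}.
\end{equation}
By (\ref{ray}) below, the integral converges for $\xi>x_0$, and for all $\xi$ if $c>0$. Outside the sector $\tau_2<0<\tau_1$, put
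\begin{equation}\label{L}
\begin{aligned}
\BL^\Psi(\tau_1,\xi_1;\tau_2,\xi_2)={}&\bigl(\one_{\tau_2<\tau_1\le0}\one_{\xi_1<\xi_2}-\one_{0\le\tau_2<\tau_1}\one_{\xi_1>\xi_2}\bigr)\frac{(\xi_1-\xi_2)^{\tau_1-\tau_2-1}}{(\tau_1-\tau_2-1)!}\\
&+(-1)^{\tau_2}\int_0^\iy A^\Psi_{\tau_1}(\xi_1+\mu)\,A^{\Psi^*}_{-\tau_2}(\xi_2+\mu)\,d\mu .
\end{aligned}
\end{equation}
Inside that sector, define the kernel by the finite recursion
\begin{equation}\label{L4}
\BL^\Psi(\tau_1,\xi_1;\tau_2,\xi_2)=\BL^\Psi(\tau_1-1,\xi_1;\tau_2-1,\xi_2)-(-1)^{\tau_2}A^\Psi_{\tau_1}(\xi_1)A^{\Psi^*}_{1-\tau_2}(\xi_2).
\end{equation}
For $\Psi=e^{-z^3/3}$ this is the cusp-Airy kernel of \cite{DJM}, as one sees by expanding its double contour integral.

\begin{theorem}\label{main}
Let $\BP$ be a dense extremal Gibbs measure.

(i) The slopes $\alpha_j=\lim_{\tau\to\iy}x^{-\tau}_j/\tau$ and $\beta_j=\lim_{\tau\to\iy}x^{\tau}_j/\tau$ exist almost surely. They are deterministic, and $\sum(\alpha_j^3+\beta_j^3)<\iy$.

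(ii) The dots form a determinantal process. There are $x_0,t_0\in\mathbb R$ and $c\ge0$ such that its kernel is $\BL^\Psi$ at heights $\xi_1,\xi_2>x_0$, and at all heights if $c>0$.

(iii) In all cases $\Psi$ determines $\BP$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\BP$ be a dense Gibbs measure for which $x_1^\tau/|\tau|\to0$ almost surely. Then $\BP$ is a mixture of affine images of the processes with $\Psi=e^{-z^3/3-tz^2/2}$, $t\in\mathbb R$.
\end{corollary}

\rem Theorem \ref{main} says that nothing outside the family (\ref{Psi}) can occur. We do not determine which members of the family are realized, and we do not treat arrays that fail to be dense.

\section{Finite systems and three identities}

\subsection{Boundary functions}

We call $\tau\mapsto x_i^\tau$ the $i$th {\em path}. It jumps down at each step to the left of line $0$, and up at each step to the right. A {\em finite system} $\Sigma$ consists of $M$ such interlacing paths, from {\em sources} $a_1>\dots>a_M$ on line $-T$ to {\em sinks} $b_1>\dots>b_M$ on line $T$. The paths stay above a {\em floor} $\ga_\tau$, $|\tau|<T$, which increases away from line $0$. The law $P$ of $\Sigma$ is uniform, and $Z$ denotes the volume of its configurations.

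Conditioning a Gibbs measure on the dots with $|\tau|\ge T$ or $i>M$ gives such a system. After a negligible perturbation its data are in general position. We use two standard facts.

\smallskip
{\bf(M)} Raising the boundary data raises $P$ stochastically (Holley's inequality). The values $\pm\iy$ are allowed, so this also compares systems with different numbers of paths.

{\bf(LC)} Marginals of $P$ are log-concave (Pr\'ekopa). Log-concave laws that give a fixed positive mass to a fixed bounded interval have a uniformly bounded exponential moment.

\smallskip
For $u=(\sg,x)$ and $v=(\tau,y)$, let $p(u,v)$ be the volume of single paths from $u$ to $v$ that stay above the floor on the lines in between; $p=0$ if $\tau\le\sg$. With $A=(p(a_i,b_j))$ we have $Z=\det A$. Set
\[
R_j(v)=\sum_i(A^{-1})_{ji}\,p(a_i,v),\qquad S(u,v)=p(u,v)-\sum_jp(u,b_j)R_j(v).
\]
By the Eynard--Mehta theorem \cite{BR}, the dots are determinantal with kernel $-S$. Above the floor and away from $u$, the function $g=S(u,\cdot)$ satisfies
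\begin{equation}\label{rows}
\pl_yg(\tau+1,y)=g(\tau,y)\quad(\tau\ge0),\qquad \pl_yg(\tau+1,y)=-g(\tau,y)\quad(\tau<0).
\end{equation}
The same holds for $R_j$, and the mirror relations hold in the variable $u$.

We write $S(u,\iy)=S(u;1,y)$ for $y$ large and $S(\iy,v)=S(-1,x;v)$ for $x$ large. These describe a path that leaves to $+\iy$, or arrives from $+\iy$, at line $0$. For large $x,y$,
\begin{equation}\label{x0}
S(-1,x;1,y)=\min(x,y)-x_0,\qquad x_0:=E\max(x^{-1}_1,x^1_1).
\end{equation}

Any minor of $S$, multiplied by $Z$, is the Lindstr\"om--Gessel--Viennot determinant of $\Sigma$ with extra sources and sinks. Planarity gives the following (see \cite{Po}).

\smallskip
{\bf(P)} Let the extra sources and sinks lie on the boundary of the domain: on its two sides, its floor, its top, or the two sides of a vertical slit hanging from the top. Then each minor is, up to sign, a ratio of volumes. If the sources and the sinks occupy disjoint arcs, the matrix $(|S(u_i,v_j)|)$ is totally nonnegative, when ordered so that the diagonal pairing does not cross. If two sources and two sinks alternate, the two terms of their minor have the same sign.

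\smallskip
A {\em boundary source} $e$ is one of the following:
\begin{itemize}
\item a point of line $-T$ (at $a_i$, where $S(a_i,\cdot)=0$, we take the derivative in the height);
\item a point on or under the floor, from which a new lowest path starts;
\item a point of line $T-1$ below $b_1$;
\item the deletion of a sink $b_j$, for which $S(e,\cdot)$ means $R_j$.
\end{itemize}
Its {\em boundary function} is $g_e=\pm S(e,\cdot)$, with the sign chosen so that $g_e(\iy)\ge0$. Let $\hat g_e=g_e/g_e(\iy)$. Sources with $g_e(\iy)=0$ contribute nothing below, by the proof of Lemma \ref{bound}, and we discard them.

Let $P^e$ be the uniform law on configurations with the extra source $e$, in which the top path leaves to $+\iy$ from line $0$. For $\tau\ge1$ and $y$ large, $\hat g_e(\tau,y)$ is the expected volume of the continuations of that path to $(\tau,y)$. It is therefore a polynomial in $y$, whose coefficients are moments under $P^e$. In particular
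\[
\hat g_e(2,y)=y-m_e,\qquad m_e=E^e\max(\mbox{top dot of line }0,\ \mbox{top dot of line }2).
\]
Order the boundary down line $-T$, along the floor, and up line $T$. By (M), $P^e$ and $m_e$ decrease in this order. The reflection $\tau\to-\tau$ defines boundary sinks and the corresponding $f_e$, $\hat f_e$ and $m'_e$. The numbers $m'_e$ increase in the same order.

\subsection{Translation, dilation and position}

The {\em marked points} are the $a_i$, the $b_j$ and the points $(\tau,\ga_\tau)$. Each of them is both a boundary source and a boundary sink. Let $x_e$ be its height and $\om_e=f_e(\iy)g_e(\iy)$.

\begin{lemma}\label{TD}
With sums over the marked points, $\sum\om_e=1$ and
\begin{align}
(\pl_x+\pl_y)S(u,v)&=\sum\om_e\,\hat f_e(u)\hat g_e(v),\label{T}\\
(x\pl_x+y\pl_y+\sg-\tau+1)S(u,v)&=\sum\om_ex_e\,\hat f_e(u)\hat g_e(v).\label{D}
\end{align}
\end{lemma}

\begin{proof}
Differentiating the definition of $S$ gives
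\[
\pl_{b_j}S=-\pl_yS(u;T,b_j)\,R_j(v),\qquad \pl_{\ga_s}S=-S(u;s,\ga_s)\,S(s,\ga_s;v),
\]
and the mirror formula for $a_i$. In each case the two factors carry the same sign at the top, namely $(-1)^{j-1}$ or $(-1)^M$. So the derivative in $x_e$ is $-f_e(u)g_e(v)$. Now $S$ is invariant under translation of all heights, and homogeneous of degree $\tau-\sg-1$. Finally, (\ref{x0}) and (\ref{T}) give $\sum\om_e=1$.
\end{proof}

Put $\psi=\sum\om_e\hat g_e$ and $\varphi=\sum\om_e\hat f_e$, and write $\psi_\tau(y)=\psi(\tau,y)$. By (\ref{T}) and (\ref{rows}),
\begin{equation}\label{top}
S(\iy;\tau,y)=\psi_{\tau+1}(y)\quad(\tau\ge0),\qquad S(\sg,x;\iy)=\varphi_{\sg-1}(x)\quad(\sg\le0).
\end{equation}
In the next lemma, $\sum_d$ denotes a sum or an integral over boundary sources.

\begin{lemma}\label{position}
Let $v=(\tau,y)$ with $\tau\ge0$.

(a) If $e$ is the point of line $-T$ at height $\xi$, then
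\[
(T+\tau)\hat g_e(\tau+1,y)+(\xi-y)\hat g_e(\tau,y)=T\psi_{\tau+1}(y)-\textstyle\sum_dc_d(e)g_d(v).
\]

(b) If $e$ is the deletion of $b_j$, then
\[
(T-\tau)\hat g_e(\tau+1,y)+(y-b_j)\hat g_e(\tau,y)=T\psi_{\tau+1}(y)+\textstyle\sum_dc_d(e)g_d(v).
\]
In both cases $c_d(e)\ge0$, and $c_d(e)$ decreases as $e$ moves up its line.

(c) If $u=(\sg,x)$ with $\sg<0$, then
\[
S(\sg-1,x;\tau,y)+S(\sg,x;\tau+1,y)=\varphi_{\sg-1}(x)\psi_{\tau+1}(y)-\MR(u,v),
\]
where $\MR$ is a positive combination of products $f_{d'}(u)g_d(v)$ of boundary functions.
\end{lemma}

\begin{proof}
Let $l_s(\xi)=S(u;s,\xi)$ and $r_s(\xi)=S(s,\xi;v)$. In (a) take $u=e$; in (b) take $l_s=R_j(s,\cdot)$ and $x=b_j$. Put $I_s=\int l_{s+1}r_s\,d\xi$ for $-T\le s<T$.

Multiplying the weight of each jump by $e^{\theta\cdot(\rm displacement)}$ multiplies $l_\tau(y)$ by $e^{\theta(y-x)}$. At $\theta=0$ the derivative of a jump kernel is its convolution square, with a minus sign for a downward jump. Hence
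\begin{equation}\label{gauge}
(y-x)\,l_\tau(y)=\sum_{s\ge0}I_s-\sum_{s<0}I_s .
\end{equation}

Let $s\ge0$. Above $\ga_{s+1}$, the integrand of $I_s-I_{s+1}$ is $\pl_\xi(l_{s+2}r_s)$, apart from the jump of $r_s$ at $y$ when $s+1=\tau$. Below $\ga_{s+1}$, the function $l_{s+2}$ vanishes and $r_s$ is constant. Thus
\begin{equation}\label{transport}
I_s-I_{s+1}=r_s(\ga_s)\int_{\ga_s}^{\ga_{s+1}}l_{s+1}\,d\xi+\one_{s+1=\tau}\,l_{\tau+1}(y),
\end{equation}
and the mirror formula holds on the left. In the same way, integrating $\pl_\xi(l_1r_{-1})$ gives
\begin{equation}\label{centre}
I_{-1}+I_0=l_1(\iy)\,r_{-1}(\iy)-\one_{\tau=0}\,l_1(y).
\end{equation}
Finally, $r_{T-1}$ is constant between consecutive sinks and vanishes above $b_1$. So $I_{T-1}$, like the first term of (\ref{transport}), is a combination of products $S(u,d')S(d,v)$, with $d'$ a boundary sink and $d$ a boundary source. The same holds for $I_{-T}$, except in case (a).

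For (a), use (\ref{transport}) and (\ref{centre}) to express all $I_s$ in (\ref{gauge}) through $I_{T-1}$. For (b), express them through $I_{-T}$. For (c), compute $I_{-1}$ and $I_0$ from their own sides and insert them in (\ref{centre}).

It remains to check the signs. In each product, $d$ and $d'$ have the same number $k$ of paths above them, and $S(d,\cdot)=(-1)^kg_d$. If $i$ sources lie above $u$, then $S(u,d')$ has sign $(-1)^{i+k}$ and $S(u,\iy)$ has sign $(-1)^i$. The sign of $R_j(d')$ is $(-1)^{j+k}$, while that of $R_j(\iy)$ is $(-1)^{j-1}$. This gives the stated signs. Each $c_d(e)$ is a positive combination of ratios $|S(e,d')/S(e,\iy)|$, and these are monotone in $e$ by (P).
\end{proof}

\section{Admissible sequences and a bound on boundary functions}

A sequence of finite systems $\Sigma_n$, with $T_n\to\iy$ and $M_n/T_n\to\iy$, is {\em admissible} if:

\smallskip
(A1) $E|x^\tau_k|$ is bounded in $n$, for each $\tau$ and $k$.

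(A2) $a_1,b_1\to\iy$. For each $K$, the gaps of $(a_i)$ and $(b_j)$ with lower end below $K$ tend to $0$ uniformly.

(A3) For each $k$, the floor that path $M-k$ imposes on the path above it is uniformly within $o(1)$ of $\ga$, in probability.

\smallskip\noindent
From now on we drop the index $n$ and pass to subsequences freely. By interlacing and (A1), the floor is bounded above.

Fix a large level $K$, above the floor. A {\em modification} of $\Sigma$ adds a source and a sink, deletes a source and a sink, or moves one of them, always at heights between $K-1$ and $O(T)$. For $K$ large it still has positive volume. Indeed, the only constraints between the two sides are $a_{k+T}<b_k$ and $b_{k+T}<a_k$. The dots $a_T,b_T$ lie below $K-1$, and below that level the indices shift equally on both sides.

\begin{lemma}\label{closure}
In an admissible sequence $a_1,b_1=O(T)$, and modifications are admissible. For fixed $\Lambda$, the top dot of each fixed line has a bounded exponential moment under $P^e$, uniformly over boundary sources of height at most $\Lambda T$.
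\end{lemma}

\begin{proof}
Given $x_1^0$, $x^\tau_1$ and the other paths, the dots $x_1^1,\dots,x_1^{\tau-1}$ are uniform order statistics conditioned on an increasing event. So $(x_1^\tau-x_1^0)/\tau$ is a nonnegative reversed submartingale, and likewise on the left. This gives $a_1,b_1=O(T)$. By Doob's inequality, for $C$ and $\Lambda$ large, we have $x_1^\tau\le C+\Lambda|\tau|/2$ for all $\tau$ with probability at least $1/2$.

Add a source and a sink at height $\Lambda T$. The second path of the new system is stochastically below the first path of $\Sigma$. So with probability at least $1/2$, the new top path is dominated by a single path conditioned to stay above $C+\Lambda(|\tau|+1)/2$.

The height $\xi$ of this single path on line $0$ is bounded below and has density proportional to $(\Lambda T-\xi)^{2T-2}\pi(\xi)$. Here $\pi\le1$ is the probability of avoiding the barrier. It is bounded away from $0$ for $\xi\ge C+\Lambda$, because the mean jump is about $\Lambda$. Hence the heights of this path on fixed lines are tight. By (LC), the top dots of the new system have bounded moments.

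For $\Lambda$ large, any modification lies below this system, and its $k$th path lies between paths $k-1$ and $k+1$ of $\Sigma$. This gives (A1) and (A3), and (A2) is clear. For $P^e$, compare with the source $(-T,\Lambda T)$ and argue in the same way, with exponent $T-1$.
\end{proof}

\begin{lemma}\label{bound}
Let $k\ge2$, and suppose that $P(x_1^\tau<h\mbox{ for }|\tau|\le k+1)$ is bounded away from $0$. Fix $\Lambda$ and $\delta>0$. Then on $[h+\delta,\iy)$, uniformly in $n$ and in boundary sources of height at most $\Lambda T$:

for $-k<\tau\le0$, we have $|\hat g_e(\tau,y)|\le Ce^{-\varepsilon y}$ for some $\varepsilon>0$;

for $\tau\ge1$, $\hat g_e(\tau,\cdot)$ is a polynomial with bounded coefficients plus $O(e^{-\varepsilon y})$.
\end{lemma}

By (A1), the hypothesis holds for all large $h$.

\begin{proof}
Fix $-k\le\tau\le0$. Cut a slit $(h,\iy)$ on line $\tau$ and forbid the paths to cross it. A superscript $h$ refers to this system, and $F=Z^h/Z=P(x_1^\tau<h)$. For $x,y>h$ put
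\[
L(x,y)=-S^h(\tau,x;\tau,y),\qquad B(x)=S^h(\tau,x;\iy),\qquad g^h(y)=g^h_e(\tau,y),\qquad\rho(y)=L(y,y).
\]
These are nonnegative by (P). Let $g(y)=g_e(\tau,y)$. The kernel $p$ is $p^h$ plus the paths through the slit, so the resolvent identity gives
\begin{equation}\label{resolvent}
\det(1+L)=\frac1F,\qquad g^h=g(1+L),\qquad g_e(\iy)=g_e^h(\iy)+\int_h^\iy gB .
\end{equation}
By Fredholm's formula,
\[
g(y)=F\sum_{m\ge0}\frac1{m!}\int\det\begin{pmatrix}g^h(y)&g^h(\xi_j)\\ L(\xi_i,y)&L(\xi_i,\xi_j)\end{pmatrix}d^m\xi .
\]
Arrange the points in decreasing order, say $\xi_1>\dots>\xi_l>y>\xi_{l+1}>\dots$. The matrix is then totally nonnegative, so its determinant is at most the product of its diagonal entries,
\[
g^h(\xi_1)L(\xi_1,\xi_2)\cdots L(\xi_l,y)\prod_{j>l}\rho(\xi_j).
\]
Also by (P), $L(x,y)\le\rho(y)B(x)/B(y)$ for $x\ge y$. The ratios of $B$ telescope, and we obtain
\[
|g(y)|B(y)\le Fe^{\int\rho}\Bigl(g^h(y)B(y)+\rho(y)\int g^hB\Bigr).
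\]

Let $q$ and $q^e$ be the densities of $x_1^\tau$ under $P$ and $P^e$. Counting configurations with exactly one dot above $h$ gives $F\rho\le q$. With the last statement of (P), it also gives $Fg^hB\le g_e(\iy)q^e$. The hypothesis bounds $B$ away from $0$ on $[h+\delta,\iy)$. Hence
\[
|\hat g_e(\tau,y)|\le C\bigl(q(y)+q^e(y)\bigr).
\]
By Lemma \ref{closure} this is a bound in $L^1(e^{\varepsilon y}dy)$. By (\ref{rows}) it becomes pointwise one line further to the right. For $\tau\ge1$, integrate (\ref{rows}) from $+\iy$; the polynomial part consists of moments under $P^e$.
\end{proof}

So along a subsequence $\psi$, $\varphi$ and $x_0$ converge. We use the same letters for their limits.

\section{All boundary functions are resolvents of one function}

Let $e_L$ and $e_R$ be the highest of the $a_i$ and of the $b_j$ below $K$. By (A2) their heights are $K-o(1)$. Define the {\em slope} $\lb_e$ to be $\max(x_e,0)/T$ on line $-T$, to be $-\max(x_e,0)/T$ on line $T$, and to be $0$ on the floor. In this section $e$ is a marked point, or a point of line $-T$ at a height between $K$ and $\Lambda T$.

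\begin{proposition}\label{means}
Uniformly in $e$, we have $m_e=x_0+\lb_e+o(1)$. For marked points, also $m_e'=x_0-\lb_e+o(1)$. If $e$ lies at or above $e_L$ or $e_R$, then
\begin{equation}\label{cauchy}
(1+\lb_e\pl_y)\hat g_e-\psi\to0
\end{equation}
wherever Lemma \ref{bound} applies.
\end{proposition}

\begin{proof}
\step{1} Take $\tau=1$ and $y$ large in Lemma \ref{position}(a),(b). For $e$ at or above $e_L$ or $e_R$, this gives
\begin{equation}\label{eps}
0\le\epsilon(e):=\frac1T\sum_dc_d(e)g_d(\iy)=\pm(m_e-x_0-\lb_e)+O(1/T),
\end{equation}
with the sign $+$ on the left and $-$ on the right. In particular $\epsilon(e_L)+\epsilon(e_R)=m_{e_L}-m_{e_R}+o(1)$.

\step{2} We show that $m_{e_L}\le m_{e_R}+o(1)$. Let $\delta=o(1)$ bound the errors in (A2) and (A3). Under $P^{e_L}$ there are $M+1$ paths, and the last $M$ are stochastically below those of $\Sigma$. So with probability $1-o(1)$, the lowest path imposes on the others a floor below $\ga+\delta$.

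The sources and sinks of the upper $M$ paths exceed those of $P^{e_R}$ by at most one gap below $K$, hence by at most $\delta$. By (M), on this event they are stochastically below $P^{e_R}$ shifted up by $\delta$. The moment bounds of Lemma \ref{closure} give the claim.

\step{3} Thus $\epsilon(e_L)$ and $\epsilon(e_R)$ tend to $0$. Since $c_d(e)$ is monotone, $\epsilon(e)\to0$ for all higher $e$, and (\ref{eps}) gives the formula for $m_e$. Between $e_L$ and $e_R$ it follows from the monotonicity of $m_e$. The formula for $m'_e$ is the mirror image.

By Lemma \ref{bound}, the sums in Lemma \ref{position}(a),(b) are $O(T\epsilon(e))$. Dividing by $T$ gives (\ref{cauchy}) on the lines $\tau\ge1$, and (\ref{rows}) gives it on the others.
\end{proof}

We also need the differences of boundary functions to relative accuracy, even when they are very small.

\begin{lemma}\label{shape}
Along a subsequence there are functions $g_\lb(\tau,y)$, continuous in $\lb$, with $g_0=\psi$ and $(1+\lb\pl_y)g_\lb=\psi$, such that for $y$ large and uniformly in $e$,
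\[
\hat g_e-g_{\lb_e}\to0,\qquad \frac{\hat g_e-\hat g_{e_R}}{m_e-m_{e_R}}+\pl_yg_{\lb_e}\to0 .
\]
\end{lemma}

\begin{proof}
Let $e_0$ be $e_R$, or a point of line $-T$ above $K$. Let $\Sigma^\circ$ be the modification that uses $e_0$ as a source and has a new sink $\eta$ at height $\Lambda'T$, where $\Lambda'\ge1+\sup|\lb_e|$. Then
\begin{equation}\label{schur}
S^\circ(e,v)=S(e,v)-S(e,\eta)\,S(e_0,v)/S(e_0,\eta).
\end{equation}
So the normalized boundary function $\hat h$ of $e$ in $\Sigma^\circ$ is an affine combination of $\hat g_e$ and $\hat g_{e_0}$. (If it is not defined, then $\hat g_e=\hat g_{e_0}$ and $e$ can be ignored.) Moreover $\hat g_{e_0}$ is the boundary function of $\eta$ in $\Sigma^\circ$. Proposition \ref{means}, applied to $\Sigma^\circ$, gives
\begin{equation}\label{ratio}
\frac{\hat g_e-\hat g_{e_0}}{m_e-m_{e_0}}=\frac{\hat h-\hat g_{e_0}}{\lb_e+\Lambda'+o(1)} .
\end{equation}
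The right side is bounded, by Lemma \ref{bound} for $\Sigma^\circ$.

Consequently, in the limit $\hat g_e$ depends only on $\lb_e$ when $\lb_e\ge0$, and the dependence is Lipschitz. For $\lb<0$, the equation $(1+\lb\pl_y)g=\psi$ has only one solution without exponential growth. This proves the first statement.

If $\lb_e\to\lb\ne0$, the second statement follows from $g_\lb-\psi=-\lb\pl_yg_\lb$. If $\lb_e\to0$, apply the first statement to $\Sigma^\circ$, with $e_0=e_R$. It shows that $\hat h\to\psi^\circ=(1-\Lambda'\pl_y)\psi$. So (\ref{ratio}) tends to $-\pl_y\psi$.
\end{proof}

\section{The limiting kernel and an equation for $\psi$}

The statements of this section are covariant under translation, so we translate until $K=0$. Then $x_e\le0$ from $e_L$ to $e_R$, and $x_e\ge0$ elsewhere. By the monotonicity of $m_e$ and $m'_e$, the weights
\begin{equation}\label{nu}
\nu_e=-\om_ex_e\,(m'_e-m'_{e_L})(m_e-m_{e_R})
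\end{equation}
are all {\em nonnegative}.

Their sum is bounded. Indeed, for large $x,y$,
\[
S(-2,x;2,y)=E\int_{\max(x_1^{-1},x_1^1)}^{\min(x,y)}\bigl(x-\max(\xi,x_1^{-2})\bigr)\bigl(y-\max(\xi,x_1^2)\bigr)d\xi .
\]
By homogeneity, the left side of (\ref{D}) is minus the expected derivative of this integral under dilation of the four dots. This is a polynomial in $x,y$, whose coefficients are bounded by third moments. It equals $\sum\om_ex_e(x-m'_e)(y-m_e)$. Evaluating at $(m'_{e_L},m_{e_R})$ bounds $\sum\nu_e$.

Let $\nu$ be a limit of the measures $\sum\nu_e\delta_{\lb_e}$. It is finite and has compact support.

\begin{proposition}\label{kernel}
Wherever Lemma \ref{bound} applies, $\MR\to0$ and $S$ converges. Let $p_0$ denote $p$ without a floor. The limit is
\[
S(u,v)=p_0(u,v)-\int_0^\iy\varphi_\sg(x+\mu)\psi_\tau(y+\mu)\,d\mu
\]
outside the sector $\sg<0<\tau$. Inside that sector,
\[
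S(\sg,x;\tau,y)=\varphi_{\sg-1}(x)\psi_\tau(y)-S(\sg-1,x;\tau-1,y).
\]
\end{proposition}

\begin{proof}
By Proposition \ref{means} and the bound on $\sum\nu_e$, the $\om$-mass of $\{|\lb_e|>\delta\}$ is $O(\delta^{-3}/T)$. Applying $\pl_x\pl_y$ to Lemma \ref{position}(c) gives
\begin{equation}\label{rankone}
(\pl_x+\pl_y)S(u,v)=\varphi(u)\psi(v)-\pl_x\pl_y\MR(u,v).
\end{equation}
Take $\sg=-2$, $\tau=2$ and $x,y$ large, and compare with (\ref{T}). This gives
\[
\MR(\iy,\iy)=-{\rm Cov}_\om(m_e,m'_e)\to0 .
\]
By Lemma \ref{bound}, $\MR$ and its derivatives then tend to $0$.

By (\ref{T}) and (\ref{rows}), the identity (\ref{rankone}) extends to all pairs of lines by differentiation. Outside the sector, $S(\sg,x+\mu;\tau,y+\mu)=p_0(u,v)$ for large $\mu$, and one of the two factors in (\ref{T}) decays exponentially. Integrating in $\mu$ gives the first formula. The second is Lemma \ref{position}(c).
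\end{proof}

\begin{proposition}\label{equation}
There is $t_0\in\mathbb R$ such that, for $\tau\ge0$ and $y$ large,
\begin{equation}\label{R}
y\psi_\tau-\tau\psi_{\tau+1}=x_0\psi_\tau+t_0\psi_\tau'+\int g_\lb''(\tau,\cdot)\,\nu(d\lb).
\end{equation}
The function $\varphi_{-\tau}$ satisfies the mirror equation, with the same $x_0$, with $-t_0$, and with $\nu$ reflected.
\end{proposition}

\begin{proof}
For large $x$, Lemma \ref{position}(c) with $\sg=-1$ gives
\[
S(-2,x;\tau,y)=(x-x_0)\psi_{\tau+1}(y)-\psi_{\tau+2}(y)+o(1),
\]
where the error does not depend on $x$. Insert this in (\ref{D}). Both sides are affine in $x$, so we may put $x=m'_{e_L}=x_0+o(1)$. We get
\[
\sum\om_ex_e(m'_e-m'_{e_L})\,\hat g_e(\tau,y)\to y\psi_{\tau+1}-(\tau+1)\psi_{\tau+2}-x_0\psi_{\tau+1}.
\]
Let $t=\sum\om_ex_e(m'_e-m'_{e_L})$, which is bounded, and let $t_0$ be its limit. The left side equals
\[
t\,\hat g_{e_R}-\sum\nu_e\,\frac{\hat g_e-\hat g_{e_R}}{m_e-m_{e_R}},
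\]
which tends to $t_0\psi_\tau+\int g'_\lb\,d\nu$ by Lemma \ref{shape}. This is (\ref{R}) on line $\tau+1$. Differentiating gives it on line $0$.

The weights (\ref{nu}) are symmetric under reflection. So it remains to compare $t$ with $t^*=\sum\om_ex_e(m_e-m_{e_R})$. For large $x,y$, the function $S(-2,x;1,y)$ is a homogeneous quadratic term plus $-x_0x+c_-$. Likewise $S(-1,x;2,y)$ is a homogeneous quadratic term plus $-x_0y+c_+$. By (\ref{D}),
\[
\sum\om_ex_e=x_0,\qquad\sum\om_ex_em'_e=2c_-,\qquad\sum\om_ex_em_e=2c_+ .
\]
By Lemma \ref{position}(c), $c_++c_-=x_0^2+o(1)$. Hence $t+t^*\to0$.
\end{proof}

By (\ref{rows}) there is a unique formal series $\Psi$, with $\Psi(0)=1$, such that the polynomial part of $\psi_\tau$ is ${\rm Res}_{z=0}\,\Psi(z)e^{zy}z^{-\tau}$. The polynomial part of $g_\lb$ corresponds in the same way to $\Psi(z)/(1+\lb z)$. So the polynomial part of (\ref{R}) reads
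\begin{equation}\label{Q}
-\frac{\Psi'(z)}{\Psi(z)}=Q(z):=x_0+t_0z+z^2\int\frac{\nu(d\lb)}{1+\lb z}.
\end{equation}
In particular $\Psi$ determines $x_0$, $t_0$ and $\nu$. The series attached to $\varphi$ is $\Psi^*$.

For $\mu>0$, let $\Sigma^\mu$ be the modification with a new source at height $\mu T+o(T)$ and a new sink at a large bounded height. In $\Sigma^\mu$, deleting that sink has slope $0$, and its boundary function is the one that the new source has in $\Sigma$. Therefore
\begin{equation}\label{add}
\psi^\mu=g_\mu,\qquad\Psi^\mu(z)=\frac{\Psi(z)}{1+\mu z},\qquad(x_0^\mu,\ t_0^\mu,\ \nu^\mu)=(x_0+\mu,\ t_0-\mu^2,\ \nu+\mu^3\delta_\mu).
\end{equation}

\begin{corollary}\label{atoms}
Let $\alpha_j=\lim a_j/T$ and $\beta_j=\lim b_j/T$. Then, for some $c\ge0$,
\[
\nu=c\,\delta_0+\sum_j\alpha_j^3\,\delta_{\alpha_j}+\sum_j\beta_j^3\,\delta_{-\beta_j}.
\]
So $\Psi$ has the form (\ref{Psi}).
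\end{corollary}

\begin{proof}
Suppose $\alpha_1>0$. Delete $a_1$ and $e_R$ from $\Sigma$. The result is admissible, so it has a measure $\tilde\nu\ge0$, supported in $(-\iy,\alpha_2]$. By (\ref{add}), $\nu=\tilde\nu+\alpha_1^3\delta_{\alpha_1}$. Iterating, we find $\sum\alpha_j^3\le\nu(\mathbb R)$. Hence $\alpha_j\to0$, and these atoms exhaust $\nu$ on $(0,\iy)$. The negative axis is the mirror image.
\end{proof}

\section{Solving the equation}

In this section $\psi$ and $g_\lb$ are taken on line $0$, unless another line is indicated.

\begin{proposition}\label{solve}
For all sufficiently large $y$, we have $\psi(y)=A_0^\Psi(y)$.
\end{proposition}

\begin{proof}
Put $G(z;y)=\mu g_\mu(y)$ for $z=-1/\mu<0$, so that $(\pl_y-z)G=\psi$. By Lemma \ref{bound}, $G$ is bounded for $z\le-1$.

\step{1} {\em A differential equation in $z$.} Let $g_{\lb\mu}$ be the function of Lemma \ref{shape} for the system $\Sigma^\mu$. For $\lb\ne\mu$,
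\[
g_{\lb\mu}=\frac{\lb g_\lb-\mu g_\mu}{\lb-\mu}.
\]
For $\lb\le0$ this follows from uniqueness of the solution. For $\lb>0$, (\ref{schur}) shows that $g_{\lb\mu}$ is an affine combination of $g_\lb$ and $g_\mu$, and the polynomial parts fix the coefficients. Continuity in $\lb$ shows that $G$ is differentiable in $z$, with $\pl_zG=\mu^2g_{\mu\mu}$.

Write (\ref{R}) for $\Sigma^\mu$ on line $0$. Using (\ref{add}) and $(1+\mu\pl_y)g_{\mu\mu}=g_\mu$, it becomes
\[
yg_\mu=x_0g_\mu+t_0g_\mu'+\int g''_{\lb\mu}\,\nu(d\lb)+\mu g_{\mu\mu}.
\]
Multiply by $\mu$, and substitute $\pl_yG=zG+\psi$ and $\mu g''_{\lb\mu}=(z^2G+z\psi+g'_\lb)/(1+\lb z)$. Away from the poles $z=-1/\alpha_j$, this gives
\begin{equation}\label{ODE}
\pl_zG=(y-Q(z))G-W(z),\qquad W(z)=t_0\psi+\int\frac{z\psi+g'_\lb}{1+\lb z}\,\nu(d\lb).
\end{equation}
So far, how large $y$ must be depends on $z$. But the difference of the two sides is annihilated by $\pl_y-z$ wherever (\ref{R}) holds for $\Sigma$. Hence (\ref{ODE}) holds there for all such $z<0$.

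\step{2} {\em Normalization.} Let $\hat\psi(z;y)=\int_0^\iy e^{-zs}\psi(y+s)\,ds$, which is analytic for ${\rm Re}\,z>-\varepsilon$. For $-\varepsilon<z<0$ we have $G=k(z)e^{zy}-\hat\psi$, for some $k(z)$. Letting $y\to\iy$ in (\ref{ODE}) gives $k'=-Qk$. So $k=\kappa\Psi$ for a constant $\kappa$.

To find $\kappa$, apply the last identity of (\ref{resolvent}) on line $0$, with $h$ large, to the source $e$ at height $\mu T$:
\[
1-\frac{P^e(x_1^0<h)}{F}=\int_h^\iy\hat g_e\,B .
\]
Here $0\le1-B(y)\le Ce^{-\varepsilon y}$. Let $n\to\iy$ and then $\mu\to\iy$. Since $g_\mu=(\kappa\Psi(z)e^{zy}-\hat\psi)/\mu$, the right side tends to $\kappa$.

On the left side, under $P^e$ the dot $x_1^0$ dominates the least of $T$ uniform points in $(x_2^0,\mu T)$, and $x^0_2$ is bounded below in probability, uniformly in $\mu$. So $P^e(x_1^0<h)\to0$, and $\kappa=1$. Thus
\begin{equation}\label{split}
\Psi(z)e^{zy}=G(z;y)+\hat\psi(z;y)\qquad(-\varepsilon<z<0).
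\end{equation}

\step{3} {\em Continuation and growth.} Fix a large $y>x_0$, and let $\Pi(z)=\prod E(-\alpha_jz)$. In the half-plane ${\rm Re}\,z\le0$, the functions $\Pi\Psi$, $1/(\Pi\Psi)$ and $\Pi W$ are analytic and $O(e^{C|z|^3})$.

By (\ref{ODE}), $H=G/(\Psi e^{zy})$ satisfies $H'=-W/(\Psi e^{zy})$, which is analytic in that half-plane. Since $G$ is locally bounded on the negative axis, $H$ tends to $0$ from both sides at each pole of $\Psi$. So $H$ is a single analytic function. Hence $G$ extends analytically to the half-plane, and by (\ref{split}) so does $\hat\psi$. By the minimum modulus theorem for $\Pi$, both are $O(\exp|z|^{7/2})$ on a sequence of half-circles of radii tending to $\iy$.

On the rays $z=re^{\pm3\pi\I/4}$ we have ${\rm Re}\,z^2=0$ and ${\rm Re}\,z^3=r^3/\sqrt2$. So (\ref{Q}) gives
\begin{equation}\label{ray}
\frac d{dr}\log|\Psi(z)e^{zy}|=-\frac1{\sqrt2}\Bigl(y-x_0+r^2\int\frac{\nu(d\lb)}{|1+\lb z|^2}\Bigr)\le-\frac{y-x_0}{\sqrt2}.
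\end{equation}
Also $W=O(1+r)$ on these rays. By (\ref{ODE}) and (\ref{split}), both $G$ and $\hat\psi$ are $O(1+r)$ there.

Now $G$ is bounded on the negative axis, and $\hat\psi$ is bounded on the imaginary axis. The sectors between these axes and the rays have opening $\pi/4$, and $7/2<4$. By the Phragm\'en--Lindel\"of theorem, $G=O(1+|z|)$ to the left of the rays, and $\hat\psi=O(1+|z|)$ between the rays and the imaginary axis.

\step{4} {\em Inversion.} For $s>0$, multiply (\ref{split}) by $e^{zs}/2\pi\I$ and integrate along the rays. The integral of $G$ vanishes, on closing the contour to the left. The integral of $\hat\psi$ can be moved to the imaginary axis, after testing against a smooth function of $s$. There it equals $\psi(y+s)$, by Fourier inversion.
\end{proof}

\begin{lemma}\label{lower}
Suppose that the hypothesis of Lemma \ref{bound} holds for all $h>h_*$ and all $k$. Then $\Psi$ determines $\psi$ on $(h_*,\iy)$. Moreover $\psi(y)=A_0^\Psi(y)$ for $y>h_*$, provided that $y>x_0$ or $c>0$.
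\end{lemma}

\begin{proof}
By Lemma \ref{bound} and (\ref{cauchy}), for each $y>h_*$ the function $G(z;y)$ is bounded for $z\le-1$, and $(\pl_y-z)G=\psi$. By Proposition \ref{solve}, (\ref{split}) and analyticity, $\Psi$ determines both $\psi$ and $G$ at heights above some $y_1$.

Let $(\tilde\psi,\tilde G)$ come from another sequence with the same $\Psi$. Alternatively, take
\[
\tilde\psi=A_0^\Psi,\qquad\tilde G(z;y)=\int_{\mathcal C}\frac{\Psi(w)e^{wy}}{w-z}\,\frac{dw}{2\pi\I},
\]
where these integrals converge. In both cases
\[
(\tilde G-G)(z;y)=\int_y^{y_1}e^{-z(y'-y)}(\psi-\tilde\psi)(y')\,dy'
\]
stays bounded as $z\to-\iy$. The Laplace transform of a function on $[0,y_1-y]$ is bounded in this direction only if the function vanishes.
\end{proof}

Differentiating, or integrating and using the polynomial parts, we obtain on the same range
\begin{equation}\label{final}
\psi_\tau=(-1)^{\max(-\tau,0)}A^\Psi_\tau,\qquad\varphi_\sg=(-1)^{\max(\sg,0)}A^{\Psi^*}_{-\sg}.
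\end{equation}

\section{Proof of the main Theorem \ref{main}}

\step{1} {\em An admissible sequence.} Condition $\BP$ on the dots with $|\tau|\ge T$ or $i>M$. Let $M\to\iy$ and then $T\to\iy$. By tail triviality and the backward martingale theorem, the conditional laws converge to $\BP$ for almost every sample. They are log-concave, so $\BP$ is log-concave and each $|x^\tau_k|$ is integrable. The conditional means therefore converge too.

For fixed $T$ and $k$, (\ref{dense}) gives $\max_{|\tau|\le T}(x^\tau_{M-k}-x^\tau_{M+1})\to0$ as $M\to\iy$. So the conditional probability that this maximum exceeds $1/T$ tends to $0$, almost surely along a subsequence.

Hence, for almost every sample and any $T_n\to\iy$, we can choose $M_n$ so that the resulting systems converge weakly to $\BP$ and satisfy (A1) and (A3). Density gives (A2).

\step{2} {\em The range of validity.} Let $h_*\ge-\iy$ be the infimum of all dots. It is deterministic, and it is the same on each line. For $j\in\mathbb Z$, the diagonals $x^{\pm T}_{T+j}$ decrease in $T$. By (\ref{dense}), their limits do not depend on $j$. These limits are at most $x^0_j$ for each $j\ge1$, so they equal $h_*$.

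Thus for $h>h_*$, only finitely many dots at or above $h$ are forced by (\ref{interlace}) to lie below one of the $x_1^\tau$, $|\tau|\le k$. Resampling them shows that $\BP(x_1^\tau<h\mbox{ for }|\tau|\le k)>0$. So Lemma \ref{bound} applies for all $h>h_*$ and all $k$.

\step{3} {\em The kernel.} By Proposition \ref{kernel}, the kernels $-S$ converge locally uniformly above $h_*$. Hence $\BP$ is determinantal, with finitely many dots of each line above each $h>h_*$. Conjugate the kernel by $(-1)^{\max(-\tau,0)}$, put $(\tau_1,\xi_1)=v$ and $(\tau_2,\xi_2)=u$, and insert (\ref{final}). This gives (\ref{L}) and (\ref{L4}).

Note that $x_0>h_*$, by (\ref{x0}). If $c>0$, then $\BL^\Psi$ is locally bounded everywhere. Since each line has infinitely many dots, this forces $h_*=-\iy$. This proves (ii).

\step{4} {\em Slopes and uniqueness.} The Taylor coefficients of $\Psi$ are moments of the top path under $\BP$, by (\ref{top}). So $\Psi$ depends neither on the sample nor on the sequence $T_n$. By Corollary \ref{atoms}, all subsequential limits of $x_j^{\mp T}/T$ agree, which proves (i).

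Finally, let two measures have the same $\Psi$. By Lemma \ref{lower}, they have the same kernel above the larger of their two values of $h_*$. These values must then coincide. Otherwise one measure would have finitely many dots of line $0$ above that height, and the other infinitely many. This proves (iii). \qed

\medskip\noindent{\em Proof of Corollary \ref{cor}}: Almost every extremal component has $\alpha_j=\beta_j=0$ for all $j$. Suppose that $c=0$. Then one of $\Psi,\Psi^*$ equals $e^{-x_0z-|t_0|z^2/2}$. Closing the contour in (\ref{A}) shows that the corresponding $A_0$ vanishes above $x_0$. So $x_1^0\le x_0$ almost surely.

This is impossible. Since $x_1^\tau\to\iy$, resampling finitely many top dots raises $x_1^0$ above any given level with positive probability. Thus $c>0$, and an affine map brings $(x_0,c)$ to $(0,1)$. \qed

\section{The cusp-Airy process is dense}

\begin{proposition}\label{example}
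The process with $\Psi=e^{-z^3/3}$, obtained in \cite{DJM} as a limit of tilings, is dense.
\end{proposition}

\begin{proof}
By symmetry take $\tau\ge0$. Let $y_0\le K$, and suppose that $R=\tau^{1/3}+|y_0|^{1/2}$ is large. Let $J$ be the interval of length $\ell=R^{-1}\log^2R$ centred at $y_0$. Assume first that $\tau\ge R^{1/2}$.

With $f(z)=-z^3/3+y_0z-\tau\log z$, the kernel on line $\tau$ is
\[
\frac1{(2\pi\I)^2}\iint e^{f(z)-f(w)}\,e^{z(y-y_0)-w(x-y_0)}\,\frac{dz\,dw}{w-z}.
\]
The function $f$ has critical points $z_\pm=p\pm\I q$. With $r=|z_\pm|$, they satisfy $y_0=4p^2-r^2$ and $\tau=2pr^2$. So $q\asymp r\asymp R$, and $p\ge c_1R^{-3/2}$.

Move the $w$-contour to the line ${\rm Re}\,w=p$. Move the $z$-contour to the arc $|z|=r$, ${\rm Re}\,z\ge-p$, continued by vertical half-lines. On the arc, with $\xi={\rm Re}\,z$,
\[
{\rm Re}\,f(z)-{\rm Re}\,f(z_+)=-\tfrac43(\xi-p)^2(\xi+2p).
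\]
On the line, with $s=|w|^2/r^2$,
\[
{\rm Re}\,f(w)-{\rm Re}\,f(z_+)=pr^2(s-1-\log s).
\]
On the half-lines, ${\rm Re}\,f$ decreases in $({\rm Im}\,z)^2$ at rate at least $p$. So the integrand has Gaussian decay of width $O(p^{-1/2})$ about $z_\pm$.

After conjugation by $e^{px}$, the residue at $w=z$ is the sine kernel $\sin q(x-y)/\pi(x-y)$. The remainder is an integral of rank-one operators on $L^2(J)$. Its trace norm is $O(\ell p^{-1/2}\log R)=O(R^{-1/4}\log^3R)$.

For any fixed $k$, the sine operator on $J$ has $k$ eigenvalues within $1/R$ of $1$, when $R$ is large \cite{Sl}. Bounding the Fredholm determinant by the product of singular values, we find that $J$ is empty with probability $O(R^{-k/5})$. By the Borel--Cantelli lemma, applied to a grid of values of $y_0$, only finitely many of these intervals are empty.

If $\tau<R^{1/2}$, compare with the line $\tau'=\lceil2R^{1/2}\rceil$. An interval of length $CR^{1/2}\ell=o(1)$ then contains more than $\tau'$ dots of that line. By interlacing, it contains a dot of line $\tau$. As $K$ is arbitrary, both requirements of density follow.
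\end{proof}

\section{Epilogue: the transversal kernel and the strip}

The kernel (\ref{L}) has the same shape as the transversal cusp-Airy kernel of \cite{AvM}. That kernel uses an extended Airy function $A_\tau$, whose decaying part is that of $A^\Psi_\tau$ for $\Psi=e^{-z^3/3}$ and whose polynomial part is that for $\Psi=1$. It agrees with the cusp-Airy function for $\tau\le3$ and differs from it for $\tau\ge4$.

By (\ref{Q}) and Proposition \ref{solve}, the polynomial parts of a dense extremal Gibbs measure determine its decaying parts. So the extended Airy functions are not among the families $A^\Psi_\tau$ allowed by Theorem \ref{main}.

The width $\rho$ of the strip between two cuts does not enter the classification. Inside the strip, the top dots interlace in the same direction as on one of its two sides. Seen from a cut, the array is therefore (\ref{interlace}), with line $0$ on one edge of the strip. So Theorem \ref{main} applies to every dense limit near a cut, for every $\rho$ and whatever the rest of the domain. Arrays whose lower dots are sparse remain to be classified.

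\end{document}
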